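\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\D}{\mathsf D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\begin{document}
\title{\Large\bf The Mean Square of the Divisor Function and a Conjecture of Ramachandra and Sankaranarayanan}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent{\bf Abstract.} Let $E(x)$ be the error term in Ramanujan's formula
$$\sum_{n\le x}d^2(n)=xP(\log x)+E(x).$$
In 2003, Ramachandra and Sankaranarayanan conjectured that $E(x)=O(x^{1/2})$ under the Riemann Hypothesis. In 2014, Jia and Sankaranarayanan obtained $E(x)=O(x^{1/2}(\log x)^5)$.

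We prove the conjecture without any hypothesis, in the stronger form
$$E(x)=O(x^{1/2}(\log x)^{-2+\e}).$$
The same bound holds in the divisor problem for $d_4(n)$.}

\section{Introduction}

Let $d(n)$ and $d_4(n)$ count the ordered factorizations of $n$ into two and four factors. Write
$$E(x)=\sum_{n\le x}d^2(n)-xP(\log x),\qquad
\Delta_4(x)=\sum_{n\le x}d_4(n)-xP_4(\log x),$$
where the main terms are the residues at $s=1$ of $\zeta^4(s)x^s/(s\zeta(2s))$ and $\zeta^4(s)x^s/s$.

In 1916, Ramanujan \cite{Ra} announced that $E(x)\ll x^{3/5+\e}$, and that the Riemann Hypothesis (RH) gives $E(x)\ll x^{1/2+\e}$. Wilson \cite{Wi} removed the hypothesis in 1922. In the other direction, a theorem of K\"uhleitner and Nowak \cite{KN} gives $E(x)=\Omega(x^{3/8})$.

The companion estimate $\Delta_4(x)\ll x^{1/2+\e}$ is due to Hardy and Littlewood \cite{HL}. In 1973, Suryanarayana and Sitaramachandra Rao \cite{SS} showed that an exponent below $1/2$ for $\Delta_4(x)$ would give $E(x)=o(x^{1/2})$. No such exponent is known.

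In 2003, Ramachandra and Sankaranarayanan \cite{RS} proved $E(x)\ll x^{1/2}(\log x)^5\log\log x$ and proposed the following.

\medskip\noindent{\bf Conjecture} (Ramachandra--Sankaranarayanan). Under RH, $E(x)=O(x^{1/2})$.\medskip

In 2014, Jia and Sankaranarayanan \cite{JS} proved
\begin{equation}\label{JS}
E(x)=O(x^{1/2}(\log x)^5),
\end{equation}
which is the best earlier bound known to us. Their proof takes absolute values in Perron's integral on the critical line, and the fourth moment of $\zeta(s)$ then accounts for the five logarithms.

We find cancellation in this integral, and so settle the conjecture unconditionally.

\begin{theorem}\label{T1}
For every $\e>0$, we have $E(x)=O(x^{1/2}(\log x)^{-2+\e})$.
\end{theorem}

\begin{theorem}\label{T2}
For every $\e>0$, we have $\Delta_4(x)=O(x^{1/2}(\log x)^{-2+\e})$.
\end{theorem}

We write $e(t)=e^{2\pi it}$ and $\cL=\log x$, and take $x$ and $T$ large. A \emph{weight function} is a smooth function, supported in a fixed compact subset of $(0,\infty)^r$, whose derivatives of each order are $O(1)$. Our estimates involve finitely many of these derivatives, so the variables of a weight function may be separated by Mellin inversion at bounded cost. Fix a weight function $\omega\ge0$ on $[1/2,2]$ with $\sum_{j\in\mathbb Z}\omega(t/2^j)=1$ for $t>0$, and put $\cA_N(t)=\sum_n\omega(n/N)n^{-1/2-it}$. Both theorems reduce to the integrals
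\begin{equation}\label{I}
I=\frac1T\int W\Bigl(\frac tT\Bigr)\cA_{N_1}(t)\cdots\cA_{N_4}(t)x^{it}\,dt,\qquad
N_1\cdots N_4\asymp x,\quad 1\le N_i\ll T,
\end{equation}
where $W$ is a weight function. If the two largest lengths have product $LT$, Section 5 saves a power of $L$. This leaves the case in which every $N_i$ is close to $x^{1/4}$. There, Sections 4 and 6 remove the variables having a prime factor of intermediate size, and those which remain are sparse. Both steps rest on the inequality of Section 3.

Several ideas are borrowed. Raising a sum to a high power and sorting by Taylor coefficients goes back to Vinogradov. The bilinear factorization of matrices in Section 4 is as in Bourgain and Kontorovich \cite{BK}. Section 5 improves, for special coefficients, the large sieve bound for monomials of Fouvry and Iwaniec \cite{FI}. It follows the principle of Bourgain and Gamburd \cite{BG} that non-concentration of long words gives a spectral gap, and it uses standard arguments for random matrix products \cite{BQ} and Gaussian wave packets \cite{CR}. The extraction of a small factor in Section 6 is modelled on \cite{Ka,BSZ,MR}, and the mean value there is computed as in \cite{BCR}.

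\section{Some lemmas}

\begin{lemma}\label{Weil}
Let $0<|h|\le Z$ and $X,Y\gg q/Z$. Let $F$ be smooth and supported in a rectangle with sides $X,Y$, with $\partial_1^i\partial_2^jF\ll(Z/X)^i(Z/Y)^j$. Then
$$\sum_{\substack{(a,q)=1\\ ab\equiv h\ ({\rm mod}\ q)}}F(a,b)=\frac{\varphi(q)}{q^2}\iint F+O(XYq^{-3/2+\e}Z^6).$$
\end{lemma}

Proof. By Poisson summation the sum is $q^{-2}\sum_{m,n}S(m,nh;q)\widehat F(m/q,n/q)$, and $\widehat F(m/q,n/q)\ll XY(1+|m|/Z^2)^{-2}(1+|n|/Z^2)^{-2}$. For $(m,n)\ne(0,0)$, Weil's bound gives $S(m,nh;q)\ll q^{1/2+\e}(|m|+|nh|)^{1/2}$.

\begin{lemma}[Bettin--Chandee]\label{BC}
Let $h\ne0$, $Z>1$ and $M_1N_2\asymp M_2N_1$. Let $f_i$ be supported on $m\asymp M_i$, with $f_i^{(j)}\ll(Z/M_i)^j$, and let $\alpha,\beta$ be supported on $n\asymp N_1$, $n\asymp N_2$. Then
\begin{align*}
\sum_{m_1n_2-m_2n_1=h}f_1(m_1)f_2(m_2)\alpha_{n_1}\beta_{n_2}
&=\sum_{(n_1,n_2)|h}\frac{(n_1,n_2)}{n_1n_2}\alpha_{n_1}\beta_{n_2}\int f_1\Bigl(\frac{t+h}{n_2}\Bigr)f_2\Bigl(\frac t{n_1}\Bigr)dt\\
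&\hspace{-1.5cm}+O\bigl(Z^{3/2}\|\alpha\|_2\|\beta\|_2(N_1N_2)^{7/20}(N_1+N_2)^{1/4+\e}(M_1M_2)^\e\bigr).
\end{align*}
\end{lemma}

See Corollary 1 of \cite{BC}.

\begin{lemma}\label{poly}
Let $p$ be a real polynomial of degree at most $d$ in $r$ variables, and let $\|p\|$ be the largest modulus of a coefficient. Then
$${\rm meas}\{t\in[-1,1]^r:|p(t)|<\eta\|p\|\}\ll\eta^{1/d},\qquad
\int_{[-1,1]^r}e(p(t))\,dt\ll\|p-p(0)\|^{-1/d}.$$
\end{lemma}

See Section 2 of \cite{SW}.

Let $p'/q'<p/q$ be neighbours among the fractions of denominator at most $N$. Then $pq'-p'q=1$ and $q+q'>N$, and the numbers between them are $(p\beta+p')/(q\beta+q')$ with $\beta>0$. Call such a number \emph{$\eta$-ordinary} if $q,q'\ge\eta N$ and $\eta^2\le\beta\le\eta^{-2}$.

\begin{lemma}\label{Farey}
In an interval of length $1$, the numbers which are not $\eta$-ordinary form $O(N^2)$ intervals of total length $O(\eta)$. For any unit vector $(a,b)$, the interval contains $O(N+\theta N^2)$ pairs of neighbours with $|aq+bq'|\le\theta N$.
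\end{lemma}

Proof. There are $O(q)$ arcs with smaller denominator $q$, each of length at most $2/(qN)$. If $q,q'\ge\eta N$, the excluded $\beta$ occupy at most $2\eta$ of the arc. Finally, $(q,q')$ determines the arc modulo $1$.

\begin{lemma}\label{dual}
Let $j\in\{2,3,4\}$. Put $N_i'=N_i$ for $i\le4-j$, and $N_i'=T/N_i$ otherwise. For some weight function $V$, the integral \eqref{I} equals
$$\frac1{(TN_1'\cdots N_4')^{1/2}}\sum_{n_1,\dots,n_4}V\Bigl(\frac{n_1}{N_1'},\dots,\frac{n_4}{N_4'}\Bigr)
e\Bigl(j\Bigl(\frac{xn_{5-j}\cdots n_4}{n_1\cdots n_{4-j}}\Bigr)^{1/j}\Bigr)+O(T^{-10}).$$
\end{lemma}

Proof. For $t\asymp T$, Poisson summation and stationary phase (Lemma 3.1 of \cite{KPY}) give
$$\cA_N(t)=\Bigl(\frac t{2\pi e}\Bigr)^{-it}\sum_n\omega^*\Bigl(\frac{nN}T,\frac tT\Bigr)n^{-1/2+it}+O(T^{-100})$$
with a weight function $\omega^*$. Insert this for the last $j$ factors, and apply stationary phase in $t$.

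\begin{lemma}[Jia--Sankaranarayanan]\label{JSl}
If $N\ll T^{1/16-\e}$ and $a(n)\ll N^{-1+\e}$, then
$$\int_{T/2}^T|\zeta(\tfrac12+it)|^4\Bigl|\sum_{N<n\le2^\e N}a(n)n^{-2it}\Bigr|^2dt\ll N^{-1+8\e}\,T\log^4T.$$
\end{lemma}

See Proposition 3 of \cite{JS}.

\begin{lemma}\label{VK}
If $Z\ge2$ and $|t|\le4Z^{20}$, then
$$\frac1{\zeta(1+it)}-\sum_{n\le Z}\frac{\mu(n)}{n^{1+it}}\ll\exp(-(\log Z)^{0.3}).$$
\end{lemma}

This follows from Perron's formula and the Vinogradov--Korobov region; see Chapter 6 of \cite{Ti}.

\section{Cancellation in a family of analytic phases}

Put $\sigma=10^{-4}$ and $C_0=10^{10}$, and fix $0<c\le\sigma/10$. Let $B\subset\mathbb R^2$ be a square of side $T^{-2c}$, and $\widetilde B\subset\mathbb C^2$ the polydisc of radius $T^{-c}$ about its centre. By repeated bisection, divide $B$ into \emph{small squares} of side $\asymp T^{-6\sigma}$. The area of a square $b$ is denoted by $|b|$.

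\begin{proposition}\label{P1}
Let $\nu$ be a finite measure on $B$. Let $w$ run over a finite set, with weights $\mu_w\ge0$ of sum at most $1$. Let $f_w:\widetilde B\to\mathbb C^2$ be holomorphic and real on $B$, with $|f_w|\le T^c$, and let $\Psi_w$ and $\mathcal E_w\ge0$ be functions on $B$. Assume the following.

{\rm(i)} For each $w$, the $w'$ with $\sup_B|f_w-f_{w'}|\le T^{-1/2}$ have total weight at most $T^{-C_0}$.

{\rm(ii)} $\int_b|\Psi_w|\,d\nu\ll|b|$ for each $w$ and each small square $b$.

{\rm(iii)} There are holomorphic functions $F_{w,w'}$ on $\widetilde B$, real on $B$ and bounded by $T$, and matrices $\mathcal M_{w'}(z)$ with $\|\mathcal M_{w'}^{\pm1}\|\ll T^c$, such that
$$\Psi_w=e(TF_{w,w'})\Psi_{w'}+O(\mathcal E_w),\qquad \nabla F_{w,w'}=\mathcal M_{w'}(f_w-f_{w'})+O(1/T)$$
at each point of $B$ where $f_w-f_{w'}$ and its first derivatives are at most $T^{-0.9}$.

Then there is $c'>0$, depending only on $c$, such that for all $|c_w|\le1$,
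$$\int_B\Bigl|\sum_w\mu_wc_w\Psi_w\Bigr|d\nu\ll T^{-c'}|B|+\sum_w\mu_w\int_B\mathcal E_w\,d\nu.$$
\end{proposition}

Proof. Put $\theta=1+\sigma/2$ and $r_i=T^{-c\theta^i}$. Let $s$ be the last index with $r_s\ge T^{-0.8\sigma}$, so that $r_s\le T^{-\sigma/2}$. For $0\le i\le s$, the squares of \emph{generation $i$} are the dyadic subsquares of $B$ of a side $\ell_i\asymp T^{-c}r_i$, where $\ell_0=T^{-2c}$. Thus $\ell_i\ge T^{-\sigma}$.

Let $b$ have generation $i$ and centre $z_b$, and let $d_i$ be least with $r_i^{d_i}\le T^{-2}$. By Cauchy's estimates, $f_w(z_b+\ell_iz)$ differs from its Taylor polynomial of degree $d_i-1$ by $O(T^{c-2})$ for bounded $z$. Sort the $w$ into \emph{classes} by rounding the coefficients of this polynomial down to multiples of $T^{-1+4\sigma}$. Within a class,
\begin{equation}\label{class}
f_w-f_{w'}\ll T^{-1+4\sigma},\qquad Df_w-Df_{w'}\ll T^{-1+5\sigma}\qquad\hbox{on }b.
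\end{equation}
Let $m_i(z,w)$ be the weight of the class of $w$, for the square of generation $i$ containing $z$. By (i), $m_0\le T^{-C_0}$. Define the \emph{index} of $(z,w)$ as the least $i\ge1$ with
\begin{equation}\label{index}
m_{i-1}(z,w)\le T^{-1/s}m_i(z,w).
\end{equation}
If there is no index, then $m_s\le T^{1-C_0}$. Since $d_s\le5/\sigma$, a square of generation $s$ has at most $T^{C_0-2}$ classes. By (ii), the pairs without an index therefore contribute $O(|B|/T)$.

Whether the index equals $i$ depends only on $w$ and on the square $b$ of generation $i$ containing $z$. Fix $i$, $b$ and a class $\cC$ of weight $m$. Let $\cC'\subset\cC$ consist of the $w$ of index $i$, choose $w_0\in\cC$, and put
$$\Sigma=\sum_{w\in\cC'}\mu_wc_we(TF_{w,w_0}).$$
By \eqref{class} and (iii), $\Sigma$ varies by $O(T^{-\sigma}m)$ on a small square. Apart from the terms $\mathcal E_w$, the contribution of $b\times\cC'$ is thus, by (ii),
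$$\int_b|\Sigma\,\Psi_{w_0}|\,d\nu\ll\int_b|\Sigma|\,dz+T^{-\sigma}m|b|.$$
It remains to prove $\int_b|\Sigma|^2dz\ll T^{-2c'}m^2|b|$, since we may then sum over $\cC$, $b$ and $i$. Expand the square, and put $g=f_w-f_{w'}$.

Suppose that $\sup_b|g|>T^{-1+3\sigma}$. By (iii), the gradient of $T(F_{w,w_0}-F_{w',w_0})$ exceeds $T^{2\sigma}$ somewhere on $b$. After rescaling $b$ to $[-1,1]^2$, this phase is within $O(1/T)$ in $C^1$ of a polynomial $p$ of degree at most $2d_0$, with $\|p-p(0)\|\gg T^\sigma$. Lemma \ref{poly} saves $T^{-\sigma/(2d_0)}$ for this pair.

Suppose instead that $\sup_b|g|\le T^{-1+3\sigma}$. Norms on polynomials of bounded degree are equivalent. So, in the variable $T^c(z-z_b)$, the Taylor coefficients of $g$ of order $j<d_i$ are
$$\ll\min(T^{-1+3\sigma}r_i^{-j},\,T^c)\le T^{c+(-1+3\sigma)/\theta}\,r_{i-1}^{-j}.$$
Those of order $j\ge d_i$ are $\ll2^jT^c$. Hence $g\ll T^{-1+4\sigma}$ on the complex polydisc of radius $10\ell_{i-1}$ about $z_b$. For given $w$, these $w'$ therefore lie in $O(1)$ classes of generation $i-1$. By \eqref{index}, each such class meeting $\cC'$ has weight at most $T^{-1/s}m$. These pairs contribute $O(T^{-1/s}m^2|b|)$, which proves Proposition \ref{P1}.

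\section{An exponential sum over a determinant equation}

\begin{proposition}\label{P2}
Let $2\le Z\le R$, $|h|\le Z$, $1\le r_i\le Z$ and $R^4/Z\le|X|\le R^4Z$. Let $F$ be smooth and supported in $[R/Z,RZ]^4$, with $|F|\le1$ and $|\nabla F|\le Z/R$. Then, for an absolute $\delta>0$,
$$\sum_{\substack{n_1n_2-n_3n_4=h\\ r_i|n_i}}F(n_1,\dots,n_4)\,e\Bigl(\frac X{n_1n_2}\Bigr)\ll Z^{O(1)}R^{2-\delta}.$$
\end{proposition}

Proof. Put $T=R^2$ and $Y=T^{\e}$, where the absolute constant $\e$ is chosen last. Exponents written $O(1)$ do not depend on $\e$. By the trivial bound, we may assume $Z\le Y$.

Let $h=0$. Write $(n_1,\dots,n_4)=(ab,a'b',ab',a'b)$ with $(b,b')=1$, and remove this condition by M\"obius inversion. Common divisors exceeding $Y$ contribute $O(Z^2R^2Y^{-1}\log^3R)$. Otherwise one of the four variables is at least $R^{1/2}Y^{-O(1)}$. The exponent pair $(1/30,13/15)$ in this variable gives $Y^{O(1)}R^{2-1/60}$.

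Now let $h\ne0$, and put $N=[T^{1/100}]$. The fractions $n_1/n_3$ are $(RZ)^{-2}$ apart, and each arises from $Z^{O(1)}$ solutions. By Lemma \ref{Farey}, those which are not $Y^{-1}$-ordinary contribute $Z^{O(1)}R^2/Y$. Every other solution factors uniquely as
$$\begin{pmatrix}n_1&n_3\\n_4&n_2\end{pmatrix}=\mathbf m\begin{pmatrix}p&q\\p'&q'\end{pmatrix},\qquad
\mathbf m=\begin{pmatrix}m_1&m_3\\m_4&m_2\end{pmatrix},\qquad\det\mathbf m=h,$$
where $p'/q'<n_1/n_3<p/q$ are neighbours. Up to factors $Y^{O(1)}$, each $m_j$ has size $R/N$ and each of $p,q,p',q'$ has size $N$. Index by $i$ the arcs with $q,q'\ge N/Y$ which meet $[Z^{-2},Z^2]$; there are $\gg N^2$ and $\ll Z^2N^2$ of them. With $z_1=m_1/m_3$ and $z_2=(R/N)^2/(m_2m_3)$, the phase is $TF_i(z)$, where
$$F_i(z)=\frac X{R^4}\cdot\frac{N^2z_2}{(pz_1+p')(qz_1+q'-hqN^2z_2/T)}.$$
Split the $\mathbf m$ into residue classes modulo $r_1\cdots r_4$ and into $Y^{O(1)}$ boxes. With a total error $O(R^2/Y)$, the coefficients in each part depend on $i$ alone. It therefore suffices to show that, for $|c_i|\le1$,
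\begin{equation}\label{holder}
\sum_{\mathbf m}\bigl|\mathbb E_i\,c_ie(TF_i(z))\bigr|^k\ll Y^{O(1)}(R/N)^2T^{-\e_0},
\end{equation}
where $\mathbb E_i$ is the average, $k=100C_0$, and $\e_0>0$ is absolute. Indeed, H\"older's inequality then finishes the proof when $\e$ is small.

Put $c=1/(100k)$. The $k$-th power is an average over tuples $w=(i_1,\dots,i_k)$, with phases $F_w=F_{i_1}+\dots+F_{i_k}$. Discard the tuples for which two of the $k$ ratios $q'/q$ are within $T^{-c}$. By Lemma \ref{Farey}, their proportion is at most $Y^{O(1)}T^{-c}$. Cover the range of $z$ by squares $B$, and apply Proposition \ref{P1} with
$$f_w=\nabla F_w,\qquad \Psi_w=e(TF_w),\qquad F_{w,w'}=F_w-F_{w'},\qquad \mathcal E_w=0.$$
Condition (iii) is clear. Fix $m_3$ and remove the factor $(m_1,m_3)$, which divides $h$. Lemma \ref{Weil} then shows that at most $Y^{O(1)}(R/N)^2|b|$ matrices in all have $z$ in a given small square $b$. So (ii) holds for the counting measure divided by $Y^{O(1)}(R/N)^2$.

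For (i), note that
$$\partial_2F_i=\frac{XN^2}{R^4}\Bigl(\frac1{z_1+p'/p}-\frac1{z_1+q'/q}\Bigr)+O(T^{-0.9}).$$
Let $G$ be the sum of these brackets over $w$, minus the sum over $w'$. It has at most $4k$ poles, all simple and with integer residues. Distinct poles are at least $N^{-2}Y^{-O(1)}$ apart. The two poles of a bracket are $1/(pq)$ apart, so each pole has at most three others within $T^{-c}/3$.

If $G\ne0$, its numerator over the monic denominator is therefore $\gg T^{-4ck}N^{-6}Y^{-O(1)}$ at a pole. This numerator has degree less than $4k$, so
$$\sup_B|G|\gg T^{-12ck}N^{-6}Y^{-O(1)}\ge T^{-1/5}.$$
Thus $\sup_B|f_w-f_{w'}|\le T^{-1/2}$ forces $G=0$. Then $w'$ is a permutation of $w$, and such $w'$ have weight $O(N^{-2k})\le T^{-C_0}$. This proves \eqref{holder} and Proposition \ref{P2}.

\section{A mean value estimate beyond the large sieve}

\begin{proposition}\label{P3}
Let $A_1,A_2,M\gg1$, $K=A_1A_2\ll T$ and $L=T/M\ge1$. Suppose that
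$$A=\max(A_1/A_2,\,A_2/A_1)\ll\min(L^2,\,T^{2/3}).$$
For a weight function $V$, put
$$y(a,q)=\Bigl(\frac{aA_2}{qA_1}\Bigr)^{1/3},\qquad S(\xi)=\sum_{(a,q)=1}V\Bigl(\frac a{A_1},\frac q{A_2}\Bigr)e(-T\xi y(a,q)).$$
Then, for an absolute $\delta_0>0$,
$$\sum_{h\asymp M}\bigl|S((h/M)^{1/3})\bigr|^2\ll KTL^{-\delta_0}.$$
\end{proposition}

The large sieve gives $KT$. If this were nearly attained, a certain vector would correlate with its images under two kinds of operators. One kind expresses that $h$ is an integer, and the other comes from $SL_2(\mathbb Z)$ acting on $(a,q)$. We show that long products of these operators satisfy Proposition \ref{P1}, which rules this out.

Proof. We may take $V$ real. The numbers $y(a,q)$ are $\gg1/K$ apart. If $K\le T^{1/4}$, expanding the square and using the second derivative test in $h$ gives $O(KM+K^2T^{5/8})$, which suffices. So let $K>T^{1/4}$. In Steps 2 and 3 we suppose that $A_1\ge A_2$; otherwise interchange $a$ and $q$ there.

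\medskip\noindent{\bf 1. Reduction to an inner product.}
On $L^2(\mathbb R,dt)$ let $\D=(2\pi iT)^{-1}d/dt$. Let $0\le\psi\le1$ be a weight function equal to $1$ near all the points $\xi_h=(h/M)^{1/3}$. Put
$$\lambda=(KT)^{-1/2}\sum_{(a,q)=1}V\Bigl(\frac a{A_1},\frac q{A_2}\Bigr)\psi(\D)\delta_{y(a,q)},\qquad
P=\psi^2(\D)\Bigl|\frac1J\sum_{0\le j<J}e(jM\D^3)\Bigr|^2,$$
where $\delta_y$ is a point mass and $J=\lceil c_1L\rceil$ with a small constant $c_1$. Then $\|\lambda\|^2=K^{-1}\int\psi^2|S|^2\ll1$.

If $|\xi-\xi_h|\le1/T$, then $M\xi^3=h+O(1/L)$, so the multiplier of $P$ is $\gg1$. Also
$$|S(\xi_h)|^2\ll T\int_{|\xi-\xi_h|\le1/T}(|S|^2+|S'/T|^2)\,d\xi,$$
and $S'/T$ has the same form as $S$. Hence it is enough to bound $\la P\lambda,\lambda\ra$ by a negative power of $L$.

We choose an absolute constant $C_1$ in Step 4. Then we choose $c,\e_1,\e_2,\delta>0$ in this order, each small in terms of those before it. The constants in $O(\e_1)$, $O(\e_2)$, $O(\delta)$ depend only on $c$, and exponents $O(1)$ are absolute. Put
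$$H=\min(L,T^{c/C_1}),\quad k=\Bigl[\frac{c\log T}{C_1\log H}\Bigr],\quad d=\Bigl[\frac1{100c}\Bigr],\quad m=\frac{(d+1)(d+4)}2.$$
We may suppose that $H$ is large. Then $T^{c/(2C_1)}\le H^k\le T^{c/C_1}$, and $H=L$ if $k\ge2$. As $L\ll T$, it suffices to derive a contradiction from
\begin{equation}\label{assume}
\la P\lambda,\lambda\ra\ge H^{-\delta}.
\end{equation}

\medskip\noindent{\bf 2. The mass of $\lambda$ is evenly spread.}
For $z=(y,\xi)$ and ${\rm Im}\,\tau>0$ put $[\tau]=|\tau|+1/{\rm Im}\,\tau$ and
$$\varphi_{z,\tau}(t)=(2T\,{\rm Im}\,\tau)^{1/4}e\bigl(T\xi(t-y)+\tfrac12T\tau(t-y)^2\bigr),\qquad\varphi_z=\varphi_{z,i}.$$
For fixed $\tau$, every $f\in L^2$ equals $T\int\la f,\varphi_{z,\tau}\ra\varphi_{z,\tau}\,dz$. We claim that, for $[\tau]\le T^c$ and every square $b$ of side $\ell=T^{-7\sigma}$,
\begin{equation}\label{spread}
T\int_b|\la\lambda,\varphi_{z,\tau}\ra|^2dz\ll|b|.
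\end{equation}

Let $(y_0,\xi_0)$ be the centre of $b$; we may assume $y_0,\xi_0\asymp1$. The Gaussians are concentrated within $T^{-1/3}$ of $z$ in both $t$ and $\D$. With negligible error, we may therefore cut $\lambda$ off smoothly to $|y(a,q)-y_0|\le2\ell$, and then to $|\D-\xi_0|\le2\ell$. By Plancherel's theorem, the left side of \eqref{spread} is then at most
$$\frac\ell K\sum_{y,y'}\widetilde V\,\widetilde V'\,\Phi(\ell T(y-y'))\,e(T\xi_0(y'-y)).$$
Here $y=y(a,q)$, $y'=y(a',q')$, $\widetilde V$ and $\widetilde V'$ are the truncated weights, and $\Phi$ is a fixed Schwartz function. The diagonal gives $O(\ell^2)$.

Otherwise put $h=aq'-a'q$, so that $y^3-y'^3=h/(Aqq')$. Only $0<|h|\le T^{8\sigma}K/T$ matters. Such $h$ exist only if $K\ge T^{1-8\sigma}$, and then $A_2\gg T^{1/7}$. Remove the condition $(a',q')=1$ by a M\"obius variable $g|h$. The remaining condition is $a(q'/g)\equiv h/g\pmod q$, and we apply Lemma \ref{Weil} with $Z\asymp T^{8\sigma}$. Its error terms contribute $O(\ell^2T^{-1/14+65\sigma})$.

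In the main term, the phase has $q'$-derivative of size $T|h|/(KA_2)\gg|h|/A_2$, while the other factors have $j$-th derivative $O(A_2^{-j})$. Two integrations by parts bound the integral by $O(\ell K/(gh^2))$. Summing over $q,g,h$ gives \eqref{spread}.

\medskip\noindent{\bf 3. Operators coming from $SL_2(\mathbb Z)$.}
We use two types of \emph{elementary operators}, each with a smooth cutoff $|\chi|\le1$ and an area-preserving map of the $(y,\xi)$-plane:
\begin{align*}
{\rm(I)}\quad&Uf=\chi(\D)e(-Ts\D^3/3)f,&&W_s(y,\xi)=(y+s\xi^2,\,\xi);\\
{\rm(II)}\quad&Uf=|(\phi^{-1})'|^{1/2}\,(\chi f)\circ\phi^{-1},&&(y,\xi)\mapsto(\phi(y),\,\xi/\phi'(y)).
\end{align*}
Thus $P$ is a sum of operators of type I, with $s=3j/L$, $|j|<J$, and positive weights at most $1/J$.

On the positive quadrant we also use the coordinates $(u,v)=\xi^{1/2}(y^2,y^{-1})$. Here $u/v=y^3$ and $v\,du-u\,dv=3\xi\,dy$. If $\phi$ is induced by $g\in SL_2(\mathbb R)$ acting on $y^3$, the map in (II) is therefore the linear map $g$ of $(u,v)$, with the appropriate sign of $g$. Moreover
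$$W_s(u,v)=\bigl(u(1+suv^3)^2,\ v(1+suv^3)^{-1}\bigr),$$
which is the Hamiltonian flow of a constant multiple of $\cH=u^2v^4=\xi^3$.

Let $\Lambda$ be large, with $\Lambda\le T^{1/100}$, and let $1/\Lambda\le\eta<1/2$. We use either of the following families of $O(\Lambda)$ matrices, retaining those whose arcs meet the range of $a/q$.
\begin{itemize}
\item[(F)] $\Lambda=AN^2$ and $\gamma_i=\left(\begin{smallmatrix}p&p'\\q&q'\end{smallmatrix}\right)$, for the neighbours of Lemma \ref{Farey} with $q,q'\ge\eta N$. We write column vectors as $\mathbf m=r(\beta,1)$, with $\eta^2\le\beta\le\eta^{-2}$.
\item[(T)] $\Lambda\le A$, $A'=[A/\Lambda]$ and $\gamma_i=\left(\begin{smallmatrix}1&iA'\\0&1\end{smallmatrix}\right)$. We write $\mathbf m=r(A'\beta,1)$, with $1\le\beta<2$.
\end{itemize}
All but $O(\eta K)$ of the pairs $(a,q)$ are uniquely $\gamma_i\mathbf m$. Here $\mathbf m$ runs over a set, independent of $i$, of at most $\eta^{-O(1)}K/\Lambda$ primitive vectors, whose values of $\beta$ are $\eta^{O(1)}\Lambda/K$ apart. The function $y_i(\beta)=y(\gamma_i\mathbf m)$ has derivative of size $1/\Lambda$, up to factors $\eta^{O(1)}$.

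For $f\in L^2$ and $f_0=\psi(\D)f$, the large sieve applied to the omitted pairs gives
$$\la f,\lambda\ra=(KT)^{-1/2}\sum_{\mathbf m}F(\beta,r)+O(\eta^{1/2}\|f\|),\qquad
F=\sum_iV(\Delta^{-1}\gamma_i\mathbf m)f_0(y_i(\beta)),$$
where $\Delta={\rm diag}(A_1,A_2)$. Apply Cauchy's inequality in $\mathbf m$. Then apply Sobolev's inequality on disjoint rectangles, of side $\eta^{O(1)}\Lambda/T$ in $\beta$ and $1$ in $\log r$. The square of the first term is
$$\ll\eta^{-O(1)}\Lambda^{-2}\sum_{j,j'\in\{0,1\}}\iint\Bigl|\Bigl(\frac\Lambda T\partial_\beta\Bigr)^j(r\partial_r)^{j'}F\Bigr|^2\chi_0(\beta,r)\,d\beta\frac{dr}r,$$
where $\chi_0\ge0$ is a smooth cutoff to slightly larger ranges. Each derivative is a sum of $O(1)$ expressions like $F$, with $f_0$ possibly replaced by $\D f_0$. Separate these by Cauchy's inequality, open the squares, and change variable from $\beta$ to $y_i(\beta)$. We obtain an operator $Q\ge0$ with
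\begin{equation}\label{Q}
|\la f,\lambda\ra|^2\le\la Qf,f\ra+O(\eta)\|f\|^2,\qquad
Q=\frac{C\eta^{-O(1)}}\Lambda\sum_l\sum_{i,i'}\psi_l(\D)U_{l,i,i'}\psi_l(\D).
\end{equation}
Here $l$ takes $O(1)$ values, $\psi_l$ is a constant multiple of $\psi$ or $\xi\psi$, and $U_{l,i,i'}$ has type II, with $\phi=y_i\circ y_{i'}^{-1}$ and matrix
$$g_{i,i'}=\Delta^{-1}\gamma_i\gamma_{i'}^{-1}\Delta.$$
Its cutoff is supported in an interval $I_{i'}$, at distance $\gg\Lambda^{-O(1)}$ from the ends. The $I_i$ have bounded overlap and lie in a fixed compact subset of $(0,\infty)$. The $j$-th derivatives of $\chi$ and $\phi^{\pm1}$ are $\ll\Lambda^{O(j)}$. By Cauchy's inequality in $i$, we have $\|Q\|\ll\eta^{-O(1)}$.

We have $\|g_{i,i'}\|\ll\Lambda$. For $i\ne i'$ the integer matrix $\gamma_i\gamma_{i'}^{-1}$ is not $\pm1$, so $g_{i,i'}$ has an off-diagonal entry $\gg1/\Lambda$. In case (F) the lower left entry is $A(q_iq'_{i'}-q'_iq_{i'})$. By Lemma \ref{Farey}, for each $i'$,
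\begin{equation}\label{smallg}
\#\{i:\|g_{i,i'}\|\le\theta\Lambda\}\ll(\theta+1/N)\Lambda.
\end{equation}

\medskip\noindent{\bf 4. Words.}
Put $H_1=\lceil H^{\e_2}\rceil$. Define $Q_1$ with $\eta=H^{-3\delta}$, using (F) with $N=H_1$ if $A\le H_1$, and (T) with $\Lambda=H_1$ otherwise. If $k\ge2$, define $Q_2$ by (F) with $N=\lceil H^2\rceil$ and $\eta=H^{-C\delta}$, where $C$ is large in terms of $m$. From now on $\Lambda$ refers to $Q_2$, so $H^4\le\Lambda\ll H^6$.

Let $\kappa=\la P\lambda,\lambda\ra$. Taking $f=P\lambda$ in \eqref{Q} gives $\la PQ_1P\lambda,\lambda\ra\ge\kappa^2/2$. Apply Jensen's inequality to the spectral measure of $P^{1/2}Q_1P^{1/2}$ at $P^{1/2}\lambda$. For the positive operator $P_1=(PQ_1)^mP$, this gives $\la P_1\lambda,\lambda\ra\ge\kappa(\kappa/2)^m$. Since $\|P_1\|\le H^{O(\delta)}$, the same argument applies to $P_1$ and $Q_2$, and
\begin{equation}\label{lower}
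\la(P_1Q_2)^{k-1}P_1\lambda,\lambda\ra\ge H^{-O(\delta)k}.
\end{equation}

Expand this operator as $\sum_w\mu_wU_w$. Each \emph{word} $w$ is a sequence of elementary operators with product $U_w$, and $\mu_w$ is the product of their weights. The composite map, also denoted by $w$, is
$$w=G_kh_{k-1}G_{k-1}\cdots h_1G_1.$$
The matrices $h_j$ come from $Q_2$. Each \emph{block} $G_j$ comes from $P_1$, and has the form
\begin{equation}\label{block}
G=W_{s_m}g_mW_{s_{m-1}}\cdots g_1W_{s_0}.
\end{equation}

Fix a compact set $\Omega\subset(0,\infty)^2$ outside which $\la\lambda,\varphi_z\ra$ is negligible, and a compact neighbourhood $\Xi\subset(0,\infty)$ of the support of $\psi$. A word is \emph{admissible} at $z\in\Omega$ if the orbit of $z$ has $\xi\in\Xi$ before each operator of type I, and $y\in I_{i'}$ before each $U_{l,i,i'}$. As $c_1$ is small, such orbits stay in a fixed compact subset of the quadrant. At any point, the admissible terms of $P$, $Q_1$ or $Q_2$ have total weight at most $H^{O(\delta)}$. Hence the words admissible at $z$ have total weight at most $H^{O(\delta)k}$.

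Let the \emph{size} of an elementary operator be a large constant for type I, and that constant times its parameter $\Lambda$ for type II. The product of the sizes in a word is at most $H^{7k}$. We choose $C_1$ so that the finitely many absolute powers of $H^{7k}$ needed here and in Step 7 are at most $T^c$. In particular, $\sum_w\mu_w\le T^c$. Also, if $w$ is admissible at $z$, then $w$ and $w^{-1}$ are holomorphic and bounded on the polydiscs of radius $T^{-c}$ about $z$ and $w(z)$, with first derivatives at most $T^c$. This holds in either system of coordinates.

\medskip\noindent{\bf 5. The jets of a block.}
In Steps 5 and 6 we use the coordinates $(u,v)$. The \emph{jet} of a map at $z$ is its Taylor polynomial of degree $d$, including the constant term. The complex jets with Jacobian $1$ form an irreducible variety $\mathcal X$ of dimension $2\binom{d+2}2-\binom{d+1}2=m$.

First let $\cH'$ be a sextic form not proportional to $\cH$. We claim that, at a generic point, the Lie algebra they generate under the Poisson bracket realizes every Taylor polynomial of degree $d+1$. Let $\mathcal S$ be the set of leading exponents of its homogeneous elements, ordering monomials by the power of $u$. It contains $\mathbf a=(2,4)$ and some $\mathbf b=(b,6-b)$ with $b\ne2$. With any two non-parallel vectors, it contains their sum minus $(1,1)$. In particular, $\mathcal S$ is infinite.

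Suppose that $\mathcal S$ is not Zariski dense. Its closure then has finitely many curve components, and at least one. Translation by $(1,3)$ carries each of them, except possibly the line spanned by $\mathbf a$, to a component. So each is a line parallel to $(2,4)$ or $(1,3)$. Likewise each is parallel to $(b,6-b)$ or $(b-1,5-b)$. For an integer $b\ne2$ this is impossible.

We may thus choose elements $f_l$ whose leading exponents form an interpolation set for polynomials of degree $d+1$. The determinant of the $(u\partial_u)^i(v\partial_v)^jf_l$, $i+j\le d+1$, then has a nonzero leading term. This proves the claim.

Next, let $uv\ne0$ at $z$, and suppose that no $g_j$ in \eqref{block} is diagonal. We claim that the rational map from $\mathbf s=(s_0,\dots,s_m)$ to the jet of $G$ has generic rank $m$. Let $\mathcal X_j$ be the Zariski closure of the jets of $W_{s_j}g_j\cdots W_{s_0}$. It is irreducible, contains $g_j\mathcal X_{j-1}$, and is invariant under the vector field of $\cH$, acting by composition on the left.

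If $\dim\mathcal X_j=\dim\mathcal X_{j-1}$, then $\mathcal X_j=g_j\mathcal X_{j-1}$ is also invariant under the field of $\cH'=\cH\circ g_j^{-1}$. The closure of its set of constant terms contains a linear image of an irreducible cubic $uv^2={\rm const}\ne0$. If the closure were just this curve, both $\cH$ and $\cH'$ would be constant on it. Then $uv^2$ and $(uv^2)\circ g_j^{-1}$ would be proportional, making $g_j$ diagonal. So the constant terms are dense in the plane, and the first claim gives $\dim\mathcal X_j=m$. Thus the dimension increases until it reaches $m$, as required.

Let $\Delta_1(\mathbf s)$ be the sum of the squares of the $m\times m$ minors of the derivative of this map. For a real unit vector $\mathbf e$, put $\Delta_2(\mathbf s)=\det(DG(z)\mathbf e,\,G(z))$. By the last claim, neither vanishes identically. Multiplying by powers of the factors $1+s_juv^3$ along the orbit turns them into polynomials in $\mathbf s,z,\mathbf e$ and the $g_j$. These factors are $\asymp1$ on admissible orbits.

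Consider the compact semialgebraic set of $(z,\mathbf e,g_1,\dots,g_m)$ with $1/R\le u,v\le R$ and $\|g_j\|\le R$, and with an off-diagonal entry of each $g_j$ at least $1/R$ in modulus. The minimum over this set of the norm of either polynomial in $\mathbf s$ is a positive semialgebraic function of $R$. For large $R$ it is therefore at least a fixed negative power of $R$; see Section 2.6 of \cite{BCRoy}. For our blocks with no $g_j$ equal to $1$, we may take $R=H^{O(\e_2)}$.

Given $z$ and $\mathbf e$, call an admissible block \emph{regular} if no $g_j$ equals $1$ and $|\Delta_1|,|\Delta_2|\ge H^{-\e_1}$. There are $H^{O(\e_2)}$ sequences $(g_j)$, and $\mathbf s$ lies in a grid of mesh $3/L\le3/H$. The jet, and its first two derivatives in $\mathbf s$, are at most $H^{O(\e_2)}$ within $H^{-\e_1}$ of an admissible $\mathbf s$. Lemma \ref{poly} and \eqref{Q} therefore give
\begin{equation}\label{irreg}
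\hbox{weight of the irregular admissible blocks}\ \le H^{-\e_2+O(\delta)}.
\end{equation}
The inverse function theorem, applied on cubes of side $H^{-O(\e_1)}$ in $\mathbf s$, gives
\begin{equation}\label{ball}
\hbox{weight of the regular blocks with jet in a ball of radius $1/H$}\ \le H^{-m+O(\e_1)}.
\end{equation}

Let $\cJ$ be the space of real polynomials in $X,Y$ without constant term, modulo terms of degree above $d$. Give it a rotation-invariant inner product in which the monomials are orthogonal. For a map $G$ near $z$, translate source and target to the origin and put $\rho(G)f=f\circ G^{-1}$. This is multiplicative along orbits, and $\|\rho(G)^{\pm1}\|\le H^{\e_1}$ for admissible blocks. Let $\cJ_-$ be the span of the $X^aY^b$ with $a>b$, and let $n\le\frac12\binom{d+2}2$ be its dimension.

We claim that for any subspace $E\subset\cJ$ of dimension $n$,
\begin{equation}\label{subspace}
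\begin{gathered}
\hbox{the regular $G$ with $\rho(\mathrm kG)E$ within $H^{-2}$ of $\cJ_-$}\\
\hbox{for some rotation $\mathrm k$ have weight at most $H^{-d^2/5}$.}
\end{gathered}
\end{equation}
Fix one such pair $\mathrm k_0,G_0$. For any other, put $\Theta=(\Theta_1,\Theta_2)=\mathrm k_0G_0(\mathrm kG)^{-1}$, with the maps centred as above. Composition with $\Theta$ moves $\cJ_-$ by at most $H^{-2+O(\e_1)}$. As $X\in\cJ_-$, the function $\Theta_1$ is within $1/H$ of $\cJ_-$. Since the Jacobian is $1$, it follows that $|\partial_X\Theta_1(0)|\ge H^{-O(\e_1)}$. The equation
$$\partial_Y\Theta_2=(1+\partial_Y\Theta_1\,\partial_X\Theta_2)/\partial_X\Theta_1$$
now determines the jet of $\Theta_2$ recursively from those of $\Theta_1$ and $\Theta_2(X,0)$, with Lipschitz constant $H^{O(\e_1)}$. Allowing three more parameters for $\mathrm k$ and $G(z)$, the jets of the $G$ lie in $H^{n+d+3+O(\e_1)}$ balls of radius $1/H$. Since $m-n-d-3\ge d^2/4$, \eqref{ball} gives \eqref{subspace}.

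\medskip\noindent{\bf 6. Few words are close to a given one.}
Let $B$ be a square of side $T^{-2c}$ with centre $z\in\Omega$, and consider the words admissible at $z$. The $j$-th \emph{stage} of a word is $G_j$, followed by $h_j$ if $j<k$. At each stage let $\mathbf e$ be the direction of the image of $(1,0)$ under the derivative of the preceding stages. Call the stage \emph{bad} if $G_j$ is irregular or $\|h_j\|<\Lambda H^{-\e_1}$. Call a word \emph{good} if it has at most $\e_1k$ bad stages.

By \eqref{smallg} and \eqref{irreg}, whatever the preceding stages, the bad choices for the next one have weight at most $H^{-\e_2/2}$. Summing stage by stage over each pattern of bad stages, we find
\begin{equation}\label{bad}
\hbox{weight of the words which are not good}\ \le2^kH^{O(\delta)k-\e_1\e_2k/2}\le H^{-\e_1\e_2k/4}.
\end{equation}
We shall show that, for each good $w$,
\begin{equation}\label{close}
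\hbox{the good $w'$ with $\sup_B|w-w'|\ll T^{-1/2}$ have weight at most }H^{-d^2k/20}.
\end{equation}
This is at most $T^{-cd^2/(40C_1)}\le T^{-C_0}$ when $c$ is small enough.

Taylor expansion on the polydisc, as in Section 3, shows that the jets of $w$ and $w'$ differ by $O(T^{-1/2+2cd})$, and so do $\rho(w)^{-1}$ and $\rho(w')^{-1}$. If $k=1$, \eqref{close} follows from \eqref{ball}. Let $k\ge2$. Cauchy's estimates give $\|\rho(w')\|\ll T^{cd}$, so $\|\rho(w')\rho(w)^{-1}\|\le2$.

At a stage which is not bad, $h_j$ has norm at least $\Lambda H^{-\e_1}$, but it sends the current point of the orbit to a bounded vector. Since $|\Delta_2|\ge H^{-\e_1}$, we get $|h_jDG_j\mathbf e|\ge\Lambda H^{-O(\e_1)}$. At any stage this length is at least $\Lambda^{-1}H^{-O(\e_1)}$. Hence
$$\|Dw(z)\|\ge\Lambda^{k-1}H^{-O(\e_1)k}.$$

Let $\rho_n$ be the $n$-th exterior power of $\rho$, and let $n_1$ be the sum of $a-b$ over the monomials of $\cJ_-$. For $h={\rm diag}(t,1/t)$ with $t\ge1$, the operator $\rho_n(h)$ multiplies the line $\wedge^n\cJ_-$ by $t^{-n_1}$, and its other eigenvalues are at least $t^{1-n_1}$. Now $\rho_n(w)^{-1}$ is triangular with respect to degree, with the same diagonal blocks as $\rho_n(Dw(z))^{-1}$. Its norm is thus at least $\|Dw(z)\|^{n_1}$. So there is a decomposable unit vector $\mathbf f\in\wedge^n\cJ$, depending only on $w$, such that all the $w'$ in \eqref{close} satisfy
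$$|\rho_n(w')\mathbf f|\le\Lambda^{-n_1(k-1)}H^{O(\e_1)k}.$$

Follow $\mathbf f$ through $w'$. Each of the first $k-1$ stages multiplies its length by at least $\Lambda^{-n_1}H^{-O(\e_1)}$, and the last by at least $H^{-O(\e_1)}$. So all but $O(\e_1k)$ of the first $k-1$ stages multiply it by at most $\Lambda^{-n_1}H$. At least $k/3$ stages have this property and are not bad.

At such a stage write $h_j=\mathrm k'\,{\rm diag}(t,1/t)\,\mathrm k$, with rotations $\mathrm k,\mathrm k'$ and $1\le t\ll\Lambda$. Let $\mathbf f_j$ be the normalized incoming vector. Then $\rho_n(\mathrm kG_j)\mathbf f_j$ has length at least $H^{-O(\e_1)}$, while its component orthogonal to $\wedge^n\cJ_-$ is $O(H/\Lambda)=O(H^{-3})$. Thus $G_j$ is among the blocks in \eqref{subspace}, for a subspace $E$ determined by the preceding stages. Summing stage by stage gives the weight $2^kH^{O(\delta)k-d^2k/15}$. This proves \eqref{close}.

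\medskip\noindent{\bf 7. The contradiction.}
We return to $z=(y,\xi)$. Put
$$\|f\|_z=\sum_{i+j\le10}T^{(i+j)/2}\|(t-y)^i(\D-\xi)^jf\|,\qquad\lambda^*(z)=\sup_{\|f\|_z\le1}|\la f,\lambda\ra|.$$
If $\mathrm h_{j,z}$ are the Hermite functions centred at $z$ on the scale $T^{-1/2}$, then $\lambda^*(z)^2\ll\sum_j(1+j)^{-2}|\la\lambda,\mathrm h_{j,z}\ra|^2$. By Plancherel's theorem,
\begin{equation}\label{max}
T\int\lambda^*(z)^2dz\ll1.
\end{equation}

Let $U$ be an elementary operator of size $Z$. If it is not admissible at $z$, then $z$ is at distance $\gg Z^{-O(1)}$ from the support of its cutoff, so $\|Uf\|\le Z^{O(1)}T^{-5}\|f\|_z$. If it is admissible and maps $z$ to $z'$, then
\begin{gather*}
\|Uf\|_{z'}\le Z^{O(1)}\|f\|_z,\\
\|U\varphi_{z,\tau}-a\,e(TS)\varphi_{z',\tau'}\|_{z'}\le(Z[\tau])^{O(1)}T^{-1/2}.
\end{gather*}
Here the derivative of the map sends the complex line through $(1,\tau)$ to that through $(1,\tau')$. For type II we have $S=0$ and $a=\chi(y)$. For type I we have $S=\frac23s\xi^3$, and $a$ is $\chi(\xi)$ times the unimodular part of $(1+2s\xi\tau)^{-1/2}$.

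To check the first inequality, move the factors defining the norm across $U$. For type I, $t-y-s\xi^2$ becomes $t-y+s(\D+\xi)(\D-\xi)$, and $\D$ is bounded on the support of $\chi$. For type II, $t-\phi(y)$ becomes $\phi(t)-\phi(y)$, and $\D-\xi/\phi'(y)$ becomes
$$\phi'(t)^{-1}(\D-\xi)+\xi\bigl(\phi'(t)^{-1}-\phi'(y)^{-1}\bigr)+O(Z^{O(1)}/T).$$
The second inequality is Taylor's formula, to second order in the phase and to order zero in the amplitude. For type I it is applied to the Fourier transform.

Iterating, we find $\|U_w\varphi_z\|\le T^{-4}$ if $w$ is not admissible at $z$. Otherwise
\begin{equation}\label{packet}
\|U_w\varphi_z-a_w(z)e(TS_w(z))\varphi_{w(z),\tau_w(z)}\|_{w(z)}\le T^{-1/2+c}.
\end{equation}
Here $|a_w|\le1$, and $[\tau_w]$, $|\nabla\tau_w|$, $|\nabla a_w|$ are at most $T^c$. The function $S_w$ is the sum of the $S$ along the orbit. Writing $w=(y_w,\xi_w)$, we have
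\begin{equation}\label{action}
dS_w=\xi_w\,dy_w-\xi\,dy,
\end{equation}
because this holds for each elementary operator.

We insert \eqref{packet} in
$$\la U_w\lambda,\lambda\ra=T\int\la\lambda,\varphi_z\ra\la U_w\varphi_z,\lambda\ra\,dz,$$
and cover $\Omega$ by squares $B$. On $B$ we need only the words admissible at its centre, since every cutoff has a margin. Put
$$\Psi_w(z)=T\la\lambda,\varphi_z\ra\,e(TS_w(z))\la\varphi_{w(z),\tau},\lambda\ra,\qquad
\mathcal E_w(z)=T^{1-5\sigma}\lambda^*(z)\lambda^*(w(z)),$$
where $\tau$ is the value of $\tau_w$ at the centre of the small square containing $z$. Freezing $\tau_w$ changes the packet by $O(T^{-6\sigma+O(c)})$ in the norm $\|\cdot\|_{w(z)}$. So the integrand, including the factor $T$, is $a_w\Psi_w+O(\mathcal E_w)$. Each $w$ is injective and preserves area, so by \eqref{max} the terms $\mathcal E_w$ contribute $O(T^{c-5\sigma})$ in total.

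We apply Proposition \ref{P1} to the good words, with $f_w=w$ and Lebesgue measure, after dividing the weights by $H^{O(\delta)k}$. Condition (i) is \eqref{close}. For a small square $b$, the squares of a grid of side $T^{-7\sigma}$ which meet $w(b)$ lie in $w(2b)$. Hence Cauchy's inequality and \eqref{spread} give (ii), for all admissible words.

For (iii), put
$$F_{w,w'}=S_w-S_{w'}-\xi_{w'}(y_w-y_{w'}).$$
Suppose that $w-w'$ and its first derivatives are at most $T^{-0.9}$ at $z$. From the definition of the Gaussians, the packet in $\Psi_w$ is $e(-T\xi_{w'}(y_w-y_{w'}))$ times that in $\Psi_{w'}$, up to $O(T^{-5\sigma})$ in the norm $\|\cdot\|_{w(z)}$. This gives the first relation in (iii). By \eqref{action},
$$dF_{w,w'}=(\xi_w-\xi_{w'})\,dy_{w'}-(y_w-y_{w'})\,d\xi_{w'}+O(T^{-1.8}),$$
which is the second, since $Dw'$ has determinant $1$ and norm at most $T^c$.

Finally, $a_w$ is constant on $B$ up to $O(T^{-c})$. Using (ii) for this error and for the words in \eqref{bad}, we obtain
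$$\sum_w\mu_w\la U_w\lambda,\lambda\ra\ll H^{O(\delta)k}(T^{-c'}+T^{-c})+H^{-\e_1\e_2k/4}+T^{-4\sigma}.$$
Since $T^{c/(2C_1)}\le H^k\le T$, this contradicts \eqref{lower} when $\delta$ is small. Hence \eqref{assume} is false, and Proposition \ref{P3} follows.

\section{Four factors of nearly equal length}

\begin{proposition}\label{P4}
Fix $C>0$. If $Tx^{-1/2}$ and all the $N_ix^{-1/4}$ lie in $[\cL^{-C},\cL^C]$, then the integral \eqref{I} is $O(\cL^{-2+\e})$.
\end{proposition}

Proof. Let $\mathcal P$ be the product of the primes in $(z_1,z_2]$, where $z_1=\exp((\log\cL)^2)$ and $z_2=x^{1/(\log\cL)^2}$. Let $\eta>0$ be a small absolute constant. Put $\theta_r=\mu(r)$ if $r|\mathcal P$ and $r\le x^\eta$, and $\theta_r=0$ otherwise. Define
$$\nu(n)=\sum_{r|n}\theta_r,\qquad\cA_N^*(t)=\sum_n\nu(n)\omega(n/N)n^{-1/2-it}.$$
We call a quantity \emph{negligible} if it is $O(\cL^{-A})$ for every $A$. By Rankin's method,
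\begin{equation}\label{Rankin}
\sum_{r|\mathcal P,\ r>x^\eta}\frac1r\le x^{-\eta/\log z_2}\prod_{p\le z_2}\Bigl(1+\frac3p\Bigr)
\end{equation}
is negligible. Hence $\nu(n)$ is the indicator of $(n,\mathcal P)=1$ for all but a negligible proportion of the $n$ in any dyadic range. As $|\nu(n)|\le d(n)$, Cauchy's inequality allows us to ignore these exceptions in the divisor sums below.

\medskip\noindent{\bf 1. A mean value formula.}
Let $N$ be one of the $N_i$. Let $b(l)\ll d(l)^{O(1)}$ be supported on $l\asymp N'$, where $N'=x^{1/4+O(\eta)}$, and put
$$\cB(t)=\cA_N^*(t)\sum_lb(l)l^{-1/2-it}=\sum_kc(k)k^{-1/2-it}.$$
For a weight function $W_1$, write $\check W_1(u)=\int W_1(v)e^{iuv}dv$ and $\Theta(u)=\sum_{h\ne0}\check W_1(hu)$. Since $W_1$ vanishes near $0$, Poisson summation gives $\Theta(u)=-\check W_1(0)$ for small $u>0$. Thus $\Theta(u)\ll(1+u)^{-1}$.

Expand $|\cB|^2$. Only pairs $k,k'$ with $h=k'-k\ll x^{O(\eta)}$ matter. For $h\ne0$, replace $(kk')^{-1/2}\check W_1(T\log(k'/k))$ by $k^{-1}\check W_1(Th/k)$. Write $k=rln$ and $k'=r'l'n'$, separate the variables, and apply Lemma \ref{BC} for fixed $r,r',h$, with $n,n'$ as the smooth variables. With $g=(rl,r'l')$, this gives
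\begin{multline}\label{mean}
\frac1T\int W_1\Bigl(\frac tT\Bigr)|\cB(t)|^2dt=\check W_1(0)\sum_k\frac{|c(k)|^2}k+O(x^{-1/80+O(\eta)})\\
+\sum_{r,r',l,l'}\frac{\theta_r\theta_{r'}b(l)\overline{b(l')}\,g}{rr'll'}\int\omega\Bigl(\frac k{lN}\Bigr)\omega\Bigl(\frac k{l'N}\Bigr)\Theta\Bigl(\frac{gT}k\Bigr)\frac{dk}k.
\end{multline}
Taking absolute values, the right side is $\ll\cL^{O(1)}$. This remains true with $\cA_N$ in place of $\cA_N^*$.

\medskip\noindent{\bf 2. The contribution of the sifted variables.}
Take $\cB=(\cA_N^*)^2$ in \eqref{mean}. By the upper bound sieve, the number of $n\asymp U$ coprime to $\mathcal P$ is $O(U\varrho(U))$, where
$$\varrho(U)=\min\Bigl(1,\frac{\log z_1}{\log(2+U)}\Bigr)+\frac{\log z_1}{\log z_2}.$$
The solutions of $n_1n_2=n_3n_4$ with $n_i\asymp N$ have the form $(ab,a'b',ab',a'b)$, with $a\asymp a'\asymp U$ and $b\asymp b'\asymp N/U$. Summing over dyadic $U\ll N$, the first term of \eqref{mean} is
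$$\ll\sum_U\varrho(U)^2\varrho(N/U)^2\ll\cL^{-2+\e}.$$

In the last term of \eqref{mean}, the part with $g>z_1$ is negligible by the decay of $\Theta$. The condition $g\le z_1$ means that $(r,r'l')=(r',l)=1$ and $g=(l,l')\le z_1$. The integral is then independent of $r,r'$. By \eqref{Rankin}, the sum of $\theta_r\theta_{r'}/(rr')$ differs negligibly from
$$\prod_{p|\mathcal P}\Bigl(1-\frac{1_{p\nmid l}+1_{p\nmid l'}}p\Bigr),$$
so it is $O(1)$. Since $\nu(gl)=\nu(l)$ for $g\le z_1$, what remains is
$$\ll\sum_{g\le z_1}\frac1g\Bigl(\sum_{l\asymp N/g}\frac{|\nu(l)|}l\Bigr)^2\ll\cL^{-2+\e}.$$
By H\"older's inequality, \eqref{I} with every $\cA_{N_i}$ replaced by $\cA^*_{N_i}$ is $O(\cL^{-2+\e})$.

\medskip\noindent{\bf 3. The contribution of the other variables.}
We make these replacements one at a time, and show that each changes $I$ negligibly. By symmetry, consider the factor $\cA_{N_1}-\cA^*_{N_1}$, each of the other three being starred or not. In this factor $n_1=rn$ with $z_1<r\le x^\eta$. Restrict to $r\asymp U$, separate the variables, and put $m=nn_2\asymp M=N_1N_2/U$. We must estimate
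$$\sum_{m\asymp M}\frac{\alpha(m)}{m^{1/2}}G(m),\qquad G(u)=\frac1T\int W\Bigl(\frac tT\Bigr)\cB(t)\Bigl(\frac xu\Bigr)^{it}dt.$$
Here $\alpha(m)\ll d(m)^{O(1)}$, and $\cB$ is the product of the sum over $r$ with the third and fourth factors. By Cauchy's inequality and Poisson summation, the square of this sum is
$$\ll\cL^{O(1)}\sum_j\int\Phi(u/M)|G(u)|^2e(ju)\,du$$
for a weight function $\Phi\ge0$. By Plancherel's theorem and \eqref{mean}, the term $j=0$ is $\ll\cL^{O(1)}M/T\ll\cL^{O(1)}/z_1$, which is negligible.

The other terms may be restricted to $|j|\le x^{O(\eta)}$. Write
$$G(u)=\sum_kc(k)k^{-1/2}\check W\bigl(T\log(x/(uk))\bigr),$$
open the square, and substitute $u=(x/k)e^{-v/T}$. The $j$-th integral becomes
$$\int\sum_{k,k'}\frac{c(k)\overline{c(k')}}{(kk')^{1/2}}\,\frac uT\,\Phi\Bigl(\frac uM\Bigr)\check W(v)\,\overline{\check W\Bigl(v+T\log\frac k{k'}\Bigr)}\,e\Bigl(\frac{jxe^{-v/T}}k\Bigr)dv.$$
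We may restrict $v$ and $h=k-k'$ to size $x^{O(\eta)}$. Fix $v$, $h$, the two values of $r$, and the sieve divisors in any starred factors. Merge $r$ with the variable of the third factor, in both $k$ and $k'$. The remaining sum is $x^{-1/2+O(\eta)}$ times a sum of the kind in Proposition \ref{P2}, with
$$R=x^{1/4},\qquad X=jxe^{-v/T},\qquad Z=x^{O(\eta)}.$$
So the terms $j\ne0$ contribute $O(x^{-\delta/4+O(\eta)})$. Choosing $\eta$ small proves Proposition \ref{P4}.

\section{The proofs of the theorems}

{\bf Proof of Theorem \ref{T2}.} Put $T_0=x^{1/2}\cL^6$. Let $\Phi\ge0$ be smooth and supported in $[-1,1]$, with integral $1$, and put $\widetilde\Phi(s)=\int\Phi(u)e^{su}du$. By Shiu's theorem \cite{Sh}, $d_4(n)$ has sum $O(y\cL^3)$ over an interval near $x$ of length $y\ge x^{1/3}$. Averaging $\Delta_4(xe^{u/T_0})$ against $\Phi(u)$ therefore gives
$$\Delta_4(x)=\frac1{2\pi i}\int_{(1/2)}\zeta^4(s)\widetilde\Phi\Bigl(\frac s{T_0}\Bigr)\frac{x^s}s\,ds+O(x^{1/2}\cL^{-3}).$$
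By symmetry, we split only the part with $t={\rm Im}\,s>0$ into smooth dyadic pieces $t\asymp T$. The pieces with $T>T_0\cL$ contribute $O(x^{1/2}\cL^{-3})$, by the decay of $\widetilde\Phi$ and the fourth moment of $\zeta(s)$. So does the smooth piece $|t|\ll\cL^{10}$, by repeated integration by parts against $x^{it}$.

In each remaining piece, Poisson summation gives $\zeta(\frac12+it)=\sum_{N\le4T}\cA_N(t)+O(T^{-10})$, with $N$ running over powers of $2$. Integration by parts removes the products for which $N_1\cdots N_4$ is not of order $x$. We are left with $x^{1/2}$ times a sum of $O(\cL^4)$ integrals \eqref{I}, in which $x^{1/4}\ll T\le x^{1/2}\cL^7$.

Arrange that $N_1\le\dots\le N_4$, and put $L=N_3N_4/T$. If $N_1N_2\le T^{1/3}$, then Lemma \ref{dual} with $j=2$, estimated trivially, gives $I\ll T^{-1/6}\cL^7$. If $N_1N_2\ge T^{5/3}$, the same follows with $j=4$. Assume that neither holds.

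Let $C$ be a large absolute constant, and suppose that $L\ge\cL^C$. Put $A_1=T/N_2$, $A_2=N_1$ and $M=T/L$. Then $A_1A_2\le T$, and
$$\frac{A_2}{A_1}=\frac{N_1N_2}T\le\min(L,T^{2/3}),\qquad\frac{A_1}{A_2}\ll\min(L\cL^{14},T^{2/3}).$$
Use Lemma \ref{dual} with $j=3$, and separate $n_3,n_4$ from the weight. Put $h=n_3n_4\asymp M$, and write $n_2=ga$, $n_1=gq$ with $(a,q)=1$. Proposition \ref{P3} applies to $A_1/g$ and $A_2/g$, with $3(xMA_1/A_2)^{1/3}\asymp T$ in place of $T$. By Cauchy's inequality in $h$,
$$I\ll(TA_1A_2M)^{-1/2}(M\cL^3)^{1/2}\sum_{g\ll T}\Bigl(\frac{A_1A_2TL^{-\delta_0}}{g^2}\Bigr)^{1/2}\ll\cL^{5/2}L^{-\delta_0/2}\ll\cL^{-7}.$$

Finally let $L<\cL^C$. Then $x^{1/2}\ll N_3N_4\le T\cL^C\le x^{1/2}\cL^{C+7}$. It follows that $Tx^{-1/2}$ and all the $N_ix^{-1/4}$ lie between fixed powers of $\cL$. There are $O((\log\cL)^4)$ such integrals, and each is $O(\cL^{-2+\e})$ by Proposition \ref{P4}. This proves Theorem \ref{T2}.

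\medskip\noindent{\bf Proof of Theorem \ref{T1}.} Put $K_0=\exp((\log\cL)^4)$ and $\mathcal R(s)=1/\zeta(s)-\sum_{k\le K_0}\mu(k)k^{-s}$. The Dirichlet series of $d^2(n)$ is
$$\frac{\zeta^4(s)}{\zeta(2s)}=\zeta^4(s)\sum_{k\le K_0}\frac{\mu(k)}{k^{2s}}+\zeta^4(s)\mathcal R(2s).$$
By Theorem \ref{T2}, the first part contributes to $E(x)$ the amount
$$\sum_{k\le K_0}\mu(k)\Delta_4(x/k^2)\ll x^{1/2}\cL^{-2+\e}\log K_0.$$
For the second part we use Perron's formula with height $x^{3/4}$ and move to the critical line, as in Section 5 of \cite{JS}. Its contribution is
$$\ll x^{1/2}\int_0^{x^{3/4}}|\zeta(\tfrac12+it)|^4|\mathcal R(1+2it)|\frac{dt}{1+t}+x^{1/4+\e}.$$
For $T/2\le t\le T$, put $Z=\max(K_0,T^{1/20})$. Lemma \ref{VK} gives
$$\mathcal R(1+2it)=\sum_{K_0<k\le Z}\mu(k)k^{-1-2it}+O(\cL^{-10}),$$
and it gives $\mathcal R(1+2it)\ll\cL^{-10}$ for $t\le1$. By Cauchy's inequality, the fourth moment and Lemma \ref{JSl}, each dyadic range contributes $O(\cL^4(K_0^{-1/3}+\cL^{-10}))$ to the integral. The second part is therefore $O(x^{1/2}\cL^{-5})$, and Theorem \ref{T1} follows.

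\section{Some remarks}

Theorem \ref{T1} shows that
$$\sum_{x<n\le x+y}d^2(n)\sim\frac1{\pi^2}\,y(\log x)^3\qquad\hbox{for}\quad x^{1/2}(\log x)^{-5+\e}\le y\le x.$$
The range stated in \cite{JS} is $y/(x^{1/2}\log x)\to\infty$.

The only zero-free region we have used is the one in Lemma \ref{VK}. In particular, the proofs do not depend on the zero-free half-plane announced in \cite{OA}.

We have not proved a bound $O(x^{1/2-\delta})$ for $\Delta_4(x)$ or $E(x)$. Our argument saves a power of $x$ in \eqref{I} unless $T=x^{1/2+o(1)}$ and every $N_i=x^{1/4+o(1)}$. Within that range, Section 6 estimates the sifted variables by absolute values, and this is the source of the exponent $-2$.

\end{document}
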